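\documentclass[twocolumn,letter]{IEEEtran}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{condition}{Condition}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\rE}{{\rm E}}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\mix}{{\rm mix}}
\newcommand{\blam}{\boldsymbol{\lambda}}
\newcommand{\bG}{{\bf G}}

\begin{document}
\title{Explicit attainment of the optimal exponents\\ in privacy amplification and channel coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the random choice from the exponential bounds for privacy amplification and channel coding.
For memoryless sources, we give a fixed hash function for which Eve's information decreases with Hayashi's exponent. This exponent is optimal above the critical rate.
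For general additive wire-tap channels, we give a code in closed form that attains Hayashi's secrecy exponent and, at high rates, Gallager's error exponent.
The same code attains the reliability function of every binary-input symmetric channel at all rates between the critical rate and the capacity.
Another code attains the reliability function of any non-degenerate discrete memoryless channel on an interval of rates below the capacity.
All the functions and encoders are constructed in deterministic polynomial time and are evaluated in nearly linear time. No efficient decoder is claimed.
\end{abstract}

\section{Introduction}
Information-theoretic security against an eavesdropper, Eve, goes back to the wire-tap channel of Wyner \cite{Wyner} and Csisz\'ar and K\"orner \cite{CK78}, and to the privacy amplification of Bennett et al.\ \cite{BBCM}.
In both models, Eve's information $I_E$ can be made exponentially small in the block length $n$ \cite{Csiszar}.
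Hayashi \cite{Hayashi} bounded its exponent
\begin{align*}
\liminf_{n\to\infty}\frac{-1}{n}\log I_E
\end{align*}
from below by means of the R\'enyi entropy of order $1+s$.
For privacy amplification above a critical rate, his exponent is the best possible \cite{HT,LYH}.
For the wire-tap channel, it is the exact exponent of i.i.d.\ random coding \cite{PTM}.
Sharp results for random hashing under other criteria continue to appear \cite{RC}.
The corresponding question for the legitimate receiver, Bob, was answered much earlier.
Above the critical rate, the random coding exponent \cite{Elias,Gal} meets the sphere-packing bound \cite{SGB}, and so it is the optimal error exponent, or \emph{reliability function}.

All these exponents are proved by averaging over an ensemble.
Even the Toeplitz matrices of \cite{Hayashi} and their economical variants \cite{HTs} consume a number of random bits proportional to $n$.
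Some member of the ensemble is good, but no efficient way to find one is known.

Deterministic constructions have so far come with weaker guarantees.
Concatenated codes \cite{Forney,Justesen,DP,BZ} and expander codes \cite{BarZem} have exponentially small error probability, but their proven exponents are below the reliability function.
Thommesen \cite{Thom} reached the random coding exponent by concatenation, with all the inner codes drawn independently at random.
The error probability and the leakage of polar codes are bounded by $2^{-n^{\beta}}$ with $\beta<1/2$ \cite{AT,CBA}.
The seedless schemes in \cite{BTV,KRVZ} do not reach the optimal secrecy exponent.
To our knowledge, no explicit construction has been shown to attain the optimal exponent even for the binary symmetric channel, either for Bob or against Eve.

The purpose of this paper is to give such constructions.
We call a sequence of functions or encoders \emph{explicit} when a deterministic algorithm prepares the $n$-th one in time polynomial in $n$, after which it can be evaluated in time $n(\log n)^{O(1)}$.
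The alphabets and the rates are regarded as constants.
Rates and input distributions enter only through approximations with vanishing error, which we take as given.

In Section \ref{s2}, we treat secret key generation without communication.
We obtain an explicit function, depending only on the alphabets and the rate, that satisfies Hayashi's bound for every memoryless source up to a factor $e^{o(n)}$.
It applies a nonlinear table to short blocks and then takes a Reed--Solomon syndrome.
The table is found by the method of conditional expectations \cite{Rag}.

In Section \ref{s3}, we treat the general additive wire-tap channel.
The code maps a field element $w$ to $(w^3,w^5)$, cuts the result into short blocks, and multiplies the blocks by all the matrices of a fixed size in turn.
The use of all inner codes is Justesen's idea \cite{Justesen}.
The differential and spectral properties of power maps are classical \cite{Nyberg}.
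It is also known that a nearly binomial distance distribution gives reliability \cite{SF} and that small bias gives secrecy \cite{DS}.
The new point is that, with a nonlinear outer code of rate $1/2$, the error probability is bounded by a product over the blocks. Thus concatenation costs nothing in the exponent over a wide range of rates.
In Section \ref{s4}, we show that for binary-input symmetric channels this range contains all the rates between the critical rate and the capacity.
We also show that an extension to all rates would solve a well-known problem on minimum distance.

In Section \ref{s5}, we drop the symmetry and attain the reliability function of a general discrete memoryless channel near its capacity.
Appendix \ref{aA} contains two elementary lemmas, and Appendices \ref{aB}--\ref{aD} prove the three theorems.

Logarithms are natural, and $v^+:=\max\{v,0\}$.
On a field of characteristic two, we write $\chi(u):=(-1)^{\Tr u}$.
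We use the basic facts on types \cite{CKbook}, the deterministic construction of binary fields \cite{Shoup}, and fast polynomial arithmetic \cite{GG}.

\section{Secret key generation without communication}\label{s2}
\subsection{Construction}
Alice and Bob share $A^n$, and Eve holds $E^n$, where the pairs $(A_i,E_i)$ are i.i.d.\ subject to $P^{AE}$ on $\cA\times\cE$.
They apply a common function $f$ with $M$ values.
We measure the result by
\begin{align*}
I_E(f):=\log M-H(f(A^n)|E^n),
\end{align*}
which bounds both $I(f(A^n):E^n)$ and the non-uniformity of the key.
Following \cite{Hayashi}, put
\begin{align*}
\tilde H_{1+s}(A|E):=-\log\sum_{a,e}P^E(e)P^{A|E}(a|e)^{1+s}.
\end{align*}

Fix a rate $0<R<\log|\cA|$.
Let $b$ be the least integer with $|\cA|^b\ge n$, and let $Q$ be the least power of two with $Q\ge|\cA|^b$.
Put $N:=\lfloor n/b\rfloor$ and $k:=\lceil nR/\log Q\rceil$.
For $e\in\cE^b$ and a joint type $\lambda$, let $S_\lambda(e)$ be the set of $a\in\cA^b$ such that $(a,e)$ has type $\lambda$.
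We need a table $\sigma:\cA^b\to\bF_Q$ with the following property, for some $\gamma\ge1$.

\begin{condition}\label{C1}
For all $e$, $\lambda$ and all $\beta\in\bF_Q\setminus\{0\}$,
\begin{align*}
\Bigl|\sum_{a\in S_\lambda(e)}\chi(\beta\sigma(a))\Bigr|^2\le\gamma\,|S_\lambda(e)|.
\end{align*}
\end{condition}

Such a table with $\gamma=O(\log^2 n)$ can be computed in polynomial time (Appendix \ref{aB}).
Fix distinct $\xi_1,\ldots,\xi_N\in\bF_Q$.
Cut the first $Nb$ letters into blocks $a_1,\ldots,a_N$, discard the rest, and define
\begin{align}
f_n(a):=\Bigl(\sum_{i=1}^N\xi_i^{\,j}\,\sigma(a_i)\Bigr)_{j=0}^{k-1}\in\bF_Q^k.\label{hash}
\end{align}
This is a Reed--Solomon syndrome of the table values, so $f_n$ is explicit.
Its range has size $M_n=Q^k=e^{nR+o(n)}$.

\subsection{Exponent}
\begin{thm}\label{T1}
For every distribution $P^{AE}$ on $\cA\times\cE$ and every $0<s\le1$,
\begin{align}
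I_E(f_n)\le\frac{M_n^s\,e^{-n\tilde H_{1+s}(A|E)}}{s}\,e^{n\delta_n},\label{e1}
\end{align}
where $\delta_n=O(\log\log n/\log n)$ does not depend on $P^{AE}$ or $s$.
\end{thm}

Without the last factor, the right hand side is the bound of \cite{Hayashi} for the average over a universal$_2$ ensemble.
Hence $f_n$ has exponent at least
\begin{align}
\max_{0\le s\le1}\ \tilde H_{1+s}(A|E)-sR.\label{e2}
\end{align}
On the other hand, for no sequence of functions of rate $R$ does the exponent of $I_E$ exceed $\sup_{s\ge0}\tilde H_{1+s}(A|E)-sR$ \cite{LYH}.
Since $\tilde H_{1+s}$ is concave in $s$, we obtain the following.

\begin{cor}
If $\frac{d}{ds}\tilde H_{1+s}(A|E)|_{s=1}<R<H(A|E)$, the explicit functions (\ref{hash}) attain the optimal exponent among all functions of rate $R$.
\end{cor}

\section{Wire-tap channel with a general additive structure}\label{s3}
Let $W^B$ and $W^E$ be the channels from Alice to Bob and to Eve.
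A code $\Phi$ has $M$ equally likely messages and a stochastic encoder.
We denote Bob's average error probability by $\epsilon_B(\Phi)$, and the mutual information between the message and Eve's output by $I_E(\Phi)$.
For a channel $W$ and an input distribution $p$ with output distribution $W_p$, define
\begin{align*}
E_0(\rho|W,p)&:=-\log\sum_y\Bigl(\sum_xp(x)W_x(y)^{\frac1{1+\rho}}\Bigr)^{1+\rho},\\
\psi(s|W,p)&:=\log\sum_{x,y}p(x)W_x(y)^{1+s}W_p(y)^{-s}.
\end{align*}
Suppose that the message has rate $R$ and the encoder's private randomness has rate $R'$.
Random coding gives the error exponent $e_r(R+R')$ \cite{Gal} and the secrecy exponent $e_\psi(R')$ \cite{Hayashi}, where
\begin{align*}
e_r(R)&:=\max_{0\le\rho\le1}E_0(\rho|W^B,p)-\rho R,\\
e_\psi(R')&:=\max_{0\le s\le1}sR'-\psi(s|W^E,p).
\end{align*}

In this section, $\cX=\bF_2^t$, $p$ is the uniform distribution $p_\mix$, and both channels are \emph{general additive} \cite{Hayashi}.
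That is, each has the form $W_x(y,y')=P(y+x,y')$ for some distribution $P$, where $y\in\cX$.
No degradedness is assumed.
Every binary-input symmetric channel is equivalent to a channel of this form, with $y'$ specifying a crossover probability.

The code has a block length $b$, an even number $\kappa\geq2$, a multiple $N$ of $2^{\kappa tb}$, and an integer $0\le l\le K:=N\kappa/2$ as its parameters.
Let $G_1,\ldots,G_N$ be a list in which every linear map $\bF_2^\kappa\to\cX^b$ occurs equally often.
Identify $\bF_2^K$ with the field $\bF_{2^K}$ by a basis.
Alice encodes a message $m\in\bF_2^{K-l}$ as follows.
\begin{enumerate}
\item She draws $r\in\bF_2^l$ uniformly and puts $w:=(m,r)\in\bF_{2^K}$.
\item She computes $c(w):=(w^3,w^5)\in\bF_2^{2K}$ and cuts it into blocks $c_1,\ldots,c_N\in\bF_2^\kappa$.
\item She sends $(G_1c_1,\ldots,G_Nc_N)\in\cX^{Nb}$.
\end{enumerate}
Bob estimates $w$ by maximum likelihood.
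We denote this code by $\Phi$, and put $M:=2^{K-l}$ and $L:=2^l$.
The encoder does not depend on the channels.

\begin{thm}\label{T2}
For all general additive $W^B$ and $W^E$, all $0\le\rho\le1$ and all $0<s\le1$,
\begin{align}
\epsilon_B(\Phi)&\le12\,(ML)^\rho\bigl(2^{-\kappa\rho}+e^{-bE_0(\rho|W^B,p_\mix)}\bigr)^N,\label{e3}\\
I_E(\Phi)&\le\frac{16\cdot40^N}{sL^s}\,e^{Nb\,\psi(s|W^E,p_\mix)}.\label{e4}
\end{align}
\end{thm}

Now let $n$, $R>0$ and $R'\ge0$ be given.
Take $b:=\lceil(\log n)^{1/3}\rceil$ and $\kappa:=2\lceil b(R+R')/\log2\rceil$, so that $2^{\kappa tb}=n^{o(1)}$.
Let $N$ be the largest multiple of $2^{\kappa tb}$ with $Nb\le n$, and put $l:=\lfloor KR'/(R+R')\rfloor$.
The remaining $o(n)$ inputs are set to zero.
Then $N=o(n)$, $M=e^{nR+o(n)}$, $L=e^{nR'+o(n)}$, and the encoder is explicit.
Since $2^{\kappa N}=(ML)^2$, Theorem \ref{T2} yields the following.

\begin{cor}\label{K2}
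These explicit codes have secrecy exponent at least $e_\psi(R')$ and error exponent at least $\tilde e(R+R')$, where
\begin{align}
\tilde e(R):=\max_{0\le\rho\le1}\min\{E_0(\rho|W^B,p_\mix)-\rho R,\ \rho R\}.\label{e5}
\end{align}
\end{cor}

The choice $R'=0$ gives an ordinary channel code with a deterministic encoder.

\section{Comparison with random coding}\label{s4}
The secrecy exponent in Corollary \ref{K2} is that of random coding at every rate.
It remains to compare $\tilde e$ with $e_r$.
In this section, we abbreviate $E_0(\rho|W^B,p_\mix)$ to $E_0(\rho)$.

The second term in (\ref{e5}) is inactive when $E_0(\rho)\le2\rho R$.
Since $E_0(\rho)\le\rho I(p_\mix:W^B)$, we have $\tilde e(R)=e_r(R)$ whenever $R\ge I(p_\mix:W^B)/2$.
For binary inputs, more is true.

\begin{lem}\label{L1}
Every binary-input symmetric channel satisfies $E_0(\rho)\le2\rho E_0'(\rho)$ for $0\le\rho\le1$.
\end{lem}

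\begin{IEEEproof}
First, consider the binary symmetric channel with crossover probability $\delta$.
Let $(q,1-q)$ be the distribution proportional to $(\delta^{\frac1{1+\rho}},(1-\delta)^{\frac1{1+\rho}})$, and put $\tau:=1-2q$.
With $h$ denoting the binary entropy, direct calculation and Pinsker's inequality give
\begin{align*}
E_0'(\rho)&=\log2-h(q)\ge\tau^2/2,\\
e^{E_0(\rho)}&=\tfrac12\bigl((1+\tau)^{1+\rho}+(1-\tau)^{1+\rho}\bigr).
\end{align*}
For fixed $\tau$, the last expression is convex in $\rho$. It equals $1$ at $\rho=0$ and $1+\tau^2$ at $\rho=1$.
Hence $e^{E_0(\rho)}\le1+\rho\tau^2\le1+2\rho E_0'(\rho)$.
In terms of $F:=e^{-E_0}$, this reads
\begin{align}
1-F(\rho)\le-2\rho F'(\rho).\label{e6}
\end{align}
For a general binary-input symmetric channel, $F$ is an average of the functions $F$ of binary symmetric channels, so (\ref{e6}) remains valid.
Combining it with $-F\log F\le1-F$ and dividing by $F$ proves the lemma.
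\end{IEEEproof}

The critical rate of such a channel is $R_{\rm cr}=E_0'(1)$.
For $R_{\rm cr}\le R<C$, where $C$ is the capacity, the maximum defining $e_r(R)$ is attained at the $\rho$ with $E_0'(\rho)=R$.
Lemma \ref{L1} then gives $\tilde e(R)=e_r(R)$.
In this range, $e_r$ is the reliability function \cite{SGB,Gal}.

\begin{cor}\label{K3}
The explicit code of rate $R$ in Section \ref{s3} attains the reliability function of every binary-input symmetric channel with $R_{\rm cr}\le R<C$.
\end{cor}

For $E_0(1)/2\le R\le R_{\rm cr}$, the choice $\rho=1$ shows that $\tilde e(R)=e_r(R)$ still holds.

Below $E_0(1)/2$, the problem changes its nature.
Consider a binary symmetric channel, and put $Z:=2\sqrt{\delta(1-\delta)}$, so that $E_0(1)=\log\frac2{1+Z}$.
Suppose that a code of rate $R$ has error exponent at least $E_0(1)-R$.
Then \emph{every} codeword has error probability at most $e^{-n(E_0(1)-2R)+o(n)}$.
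Of two codewords at Hamming distance $d$, one has error probability at least $Z^de^{-o(n)}$.
Therefore
\begin{align*}
\frac dn\ge\frac{E_0(1)-2R}{\log(1/Z)}-o(1).
\end{align*}
Let $\delta_*<1/2$ satisfy $\log2-h(\delta_*)=2R$, and choose the channel with $Z=\delta_*/(1-\delta_*)$.
The right hand side becomes $\delta_*-o(1)$.
Thus explicit attainment of $e_r$ at all rates would give explicit binary codes with half the Gilbert--Varshamov rate at every distance.
To our knowledge, this is open; see \cite{TaShma} for distances near $1/2$.

\section{Channel coding without symmetry}\label{s5}
The proof of (\ref{e3}) uses the fact that the confusability of two codewords depends only on their difference.
For a general channel from $\cX$ to $\cY$, we exchange the roles of the two codes: the outer code is linear, and the inner code is a nonlinear table.

Fix $R>0$ and an input distribution $p$.
Put $b:=\lceil(\log n)/R\rceil$, and let $Q$ be the least power of two with $Q\ge e^{3Rb/2}$, so that $Q\ge n$.
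Let $N$ be the largest multiple of three with $Nb\le n$, and put $k:=2N/3$.
Let $\cC\subset\bF_Q^N$ be a Reed--Solomon code of dimension $k$.
Its size is $M=Q^k=e^{nR+o(n)}$.
Let $p_b$ be a type of length $b$ with $p_b\to p$, and let $\Omega\subset\cX^b$ be its type class.

We consider joint types $\lambda$ on $\cX\times\cY$ whose first marginal is $p_b$.
For $x\in\Omega$, let $T_\lambda(x)$ be the set of $y\in\cY^b$ such that $(x,y)$ has type $\lambda$.
For a fixed $y$ whose type is the second marginal of $\lambda$, let $r(\lambda)$ be the fraction of $x\in\Omega$ with $y\in T_\lambda(x)$.
For $\lambda$ and $\lambda'$ with the same second marginal, define the kernel
\begin{align*}
K_{\lambda\lambda'}(x,x'):=\frac{|T_\lambda(x)\cap T_{\lambda'}(x')|}{|T_\lambda(x)|}\in[0,1].
\end{align*}
Each row of this kernel has mean $r(\lambda')$.
By permutation invariance, so does each column.
For a kernel $K$ with mean $r$, we write $\bar r:=\max\{r,1/Q\}$.
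We need a table $\tau:\bF_Q\to\Omega$ with the following property, for some $\gamma\ge1$.

\begin{condition}\label{C2}
For every $K=K_{\lambda\lambda'}$ and all $\beta,\beta'\in\bF_Q$,
\begin{align*}
\Bigl|\sum_{u\ne u'}\bigl(K(\tau(u),\tau(u'))-r\bigr)\chi(\beta u+\beta'u')\Bigr|\le\gamma\,Q\sqrt{\bar r}.
\end{align*}
\end{condition}

Such a table with $\gamma=O(\log^2n)$ can be computed in polynomial time (Appendix \ref{aD}).
The code $\Phi_n$ sends $c\in\cC$ as $(\tau(c_1),\ldots,\tau(c_N))$, padded to length $n$.
It is explicit and does not depend on the channel.

\begin{thm}\label{T3}
For every channel $W$ from $\cX$ to $\cY$,
\begin{align*}
&\liminf_{n\to\infty}\frac{-1}n\log\epsilon_B(\Phi_n)\\
&\quad\ge\max_{0\le\rho\le1/2}\min\Bigl\{E_0(\rho|W,p)-\rho R,\ \frac{\rho R}2\Bigr\}.
\end{align*}
\end{thm}

Put $E_0(\rho|W):=\max_pE_0(\rho|W,p)$.
The sphere-packing bound \cite{SGB} states that the reliability function is at most $\sup_{\rho\ge0}E_0(\rho|W)-\rho R$ at any rate near which this quantity is finite.
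The ratio $E_0(\rho|W)/\rho$ is non-increasing and at most the capacity $C$.
Hence, if $R>2E_0(1/2|W)$, the supremum is attained at some $\rho\le1/2$.
If also $R\ge2C/3$, then $E_0(\rho|W)-\rho R\le\rho R/2$.
Taking the optimal $p$ in Theorem \ref{T3}, we obtain the following.

\begin{cor}\label{K4}
Explicit codes attain the reliability function of any discrete memoryless channel at all rates with
\begin{align*}
\max\{2C/3,\ 2E_0(1/2|W)\}<R<C.
\end{align*}
\end{cor}

This interval is empty only in the degenerate case $E_0(1/2|W)=C/2$.
In that case, the information density is constant under some capacity-achieving input, as it is for a noiseless channel.

\section{Discussion}
The exponents of random hashing and random coding can be attained by deterministic polynomial-time constructions.
For privacy amplification, this holds for every memoryless source and every rate.
Since that task has no decoder, the whole protocol is efficient, and it uses neither a seed nor communication.
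For channel coding, it holds above the critical rate for binary-input symmetric channels and near the capacity for general channels.

Several questions remain.
Our decoders search through the code, and we do not know whether the reliability function can be attained with polynomial-time decoding.
The secrecy bound (\ref{e4}) is proved only for general additive channels and for a uniform message.
For general channels, we have not reached the critical rate.
Finally, the factors $e^{o(n)}$ in our bounds are large at practical block lengths.

\appendices

\section{Two elementary lemmas}\label{aA}
\begin{lem}\label{L2}
For $x\ge0$ and $0<s\le1$,
\begin{align*}
x\log x-x+1\le\frac1s|x-1|^{1+s}.
\end{align*}
\end{lem}

\begin{IEEEproof}
For $x\le1$, the inequality $\log x\le x-1$ bounds the left side by $(x-1)^2\le|x-1|^{1+s}$.
For $x\ge1$, integrate $\log x\le(x-1)^s/s$ from $1$ to $x$.
\end{IEEEproof}

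The next lemma is a form of the method of conditional expectations \cite{Rag}.
Elements $x_1,x_2,\ldots$ of a finite set are chosen one at a time, and there are $\Lambda$ \emph{tests}.
At step $t$, test $\nu$ receives an increment $d_{\nu,t}$, which is a function of $x_1,\ldots,x_t$.

\begin{lem}\label{L3}
Suppose that, given the earlier choices, every $d_{\nu,t}$ has absolute value at most $1/2$ and has mean zero for uniform $x_t$.
Choose $x_t$ to minimize
\begin{align*}
\Theta_t:=\sum_\nu\Bigl(\prod_{j\le t}(1+d_{\nu,j})+\prod_{j\le t}(1-d_{\nu,j})\Bigr).
\end{align*}
Then, for all $\nu$ and $t$,
\begin{align*}
\Bigl|\sum_{j\le t}d_{\nu,j}\Bigr|\le\log(2\Lambda)+\sum_{j\le t}d_{\nu,j}^2.
\end{align*}
\end{lem}

\begin{IEEEproof}
The mean of $\Theta_t$ for uniform $x_t$ is $\Theta_{t-1}$, so $\Theta_t\le\Theta_0=2\Lambda$.
Each product is positive, and hence at most $2\Lambda$.
Now use $\log(1+d)\ge d-d^2$ for $|d|\le1/2$.
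\end{IEEEproof}

In both applications, the numbers of steps, choices and tests are polynomial in $n$. The increments are rational numbers of polynomial length that can be computed in polynomial time.
Thus the procedure runs in polynomial time.

\section{Proof of Theorem \ref{T1}}\label{aB}
\subsection{The table}
Choose the values $\sigma(a)\in\bF_Q$ one at a time.
For each non-empty $S=S_\lambda(e)$ and each $\beta\ne0$, introduce a test.
Its increment at $a$ is $\chi(\beta\sigma(a))/\lceil2\sqrt{|S|}\,\rceil$ if $a\in S$, and zero otherwise.
The squares of these increments sum to at most $1/4$.
Lemma \ref{L3} gives
\begin{align*}
\Bigl|\sum_{a\in S}\chi(\beta\sigma(a))\Bigr|\le3\sqrt{|S|}\bigl(\log(2\Lambda)+\tfrac14\bigr).
\end{align*}
Since $\Lambda$ is polynomial in $n$, Condition \ref{C1} holds with $\gamma=O(\log^2n)$.

\subsection{Eve's information}
The discarded letters are independent of the others, so we work with $Nb$ letters.
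Write $f=f_n$ and $M=M_n$.
Norms are taken on pairs $(v,e)$, where $v\in\bF_Q^k$ is uniform and $e$ is independent of $v$ with Eve's distribution.
Put $g(v,e):=M\Pr[f(A^{Nb})=v|e]$.
Since $g$ has mean one, Lemma \ref{L2} gives
\begin{align}
I_E(f)=\rE[g\log g-g+1]\le\frac1s\|g-1\|_{1+s}^{1+s}.\label{b1}
\end{align}

Let $\blam=(\lambda_1,\ldots,\lambda_N)$ be the vector of the joint types of the blocks, and let $P(\blam)$ be its probability.
We only consider vectors with $P(\blam)>0$.
Their number is $J\le(b+1)^{N|\cA||\cE|}$.
Put $S(e):=\prod_iS_{\lambda_i}(e_i)$.
For $a\in S(e)$, the conditional probability $P(a|e)$ is a constant $\pi(\blam)$.
Hence $g-1=\sum_{\blam}g_{\blam}$, where
\begin{align*}
g_{\blam}(v,e):=\pi(\blam)\sum_{a\in S(e)}\bigl(M\,1[f(a)=v]-1\bigr).
\end{align*}
Clearly $\|g_{\blam}\|_1\le2P(\blam)$.

To bound the $2$-norm, identify $\alpha\in\bF_Q^k$ with the polynomial $\alpha(\xi)=\sum_j\alpha_j\xi^j$.
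Then $\alpha\cdot f(a)=\sum_i\alpha(\xi_i)\sigma(a_i)$, and Parseval's identity gives
\begin{align*}
\rE_v\,g_{\blam}(v,e)^2=\pi(\blam)^2\sum_{\alpha\ne0}\prod_{i=1}^N\Bigl|\sum_{a\in S_{\lambda_i}(e_i)}\!\!\chi(\alpha(\xi_i)\sigma(a))\Bigr|^2.
\end{align*}
If $\alpha(\xi_i)\ne0$, the $i$-th factor is at most $\gamma|S_{\lambda_i}(e_i)|$ by Condition \ref{C1}.
Otherwise it is $|S_{\lambda_i}(e_i)|^2\le Q|S_{\lambda_i}(e_i)|$.
A nonzero $\alpha$ vanishes at $j<k$ of the points $\xi_i$.
At most $Q^{k-j}$ polynomials vanish at $j$ given points.
Summing over the possible sets of zeros, we get
\begin{align*}
\rE_v\,g_{\blam}(v,e)^2\le(2\gamma)^NM\,\pi(\blam)^2|S(e)|.
\end{align*}
The mean of $\pi(\blam)|S(e)|$ over $e$ is $P(\blam)$.
Therefore
\begin{align*}
\|g_{\blam}\|_2^2\le(2\gamma)^NM\,\pi(\blam)P(\blam).
\end{align*}

By H\"older's inequality,
\begin{align*}
\|g_{\blam}\|_{1+s}^{1+s}&\le\|g_{\blam}\|_1^{1-s}\|g_{\blam}\|_2^{2s}\\
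&\le2(2\gamma)^NM^sP(\blam)\pi(\blam)^s.
\end{align*}
We also have $\sum_{\blam}P(\blam)\pi(\blam)^s=e^{-Nb\tilde H_{1+s}(A|E)}$.
Thus, by convexity,
\begin{align*}
\|g-1\|_{1+s}^{1+s}&\le J^s\sum_{\blam}\|g_{\blam}\|_{1+s}^{1+s}\\
&\le2J(2\gamma)^NM^se^{-Nb\tilde H_{1+s}(A|E)}.
\end{align*}
Replacing $Nb$ by $n$ costs a factor of at most $|\cA|^b$.
Since $N=O(n/\log n)$, the logarithm of $2J(2\gamma)^N|\cA|^b$ is $O(n\log\log n/\log n)$.
Together with (\ref{b1}), this proves (\ref{e1}).

\section{Proof of Theorem \ref{T2}}\label{aC}
Put $Q:=2^\kappa$, and let $\bG$ be the block diagonal map with blocks $G_1,\ldots,G_N$.
Let $G$ be a uniformly random linear map $\bF_2^\kappa\to\cX^b$.
The vectors $Gu$ with $u\ne0$ are uniform and pairwise independent.
For any function $F\ge0$, the inequality of arithmetic and geometric means gives
\begin{align}
\prod_{i=1}^NF(G_i)\le(\rE_GF(G))^N.\label{c1}
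\end{align}

\subsection{The outer code}
Let $\mu_m$ be the distribution of $c(w)$ given the message $m$.

\begin{lem}\label{L4}
(i) For every $\Delta\in\bF_2^{2K}$, at most $12$ ordered pairs $w\ne w'$ satisfy $c(w)+c(w')=\Delta$.

(ii) Every non-trivial character $\omega$ of $\bF_2^{2K}$ satisfies
\begin{align*}
\rE_m|\rE_{c\sim\mu_m}\omega(c)|^2\le16/L.
\end{align*}
\end{lem}

\begin{IEEEproof}
(i) Write $\Delta=(\Delta_1,\Delta_2)$, $d:=w+w'\ne0$ and $\pi:=ww'$.
Then $\Delta_1=d^3+d\pi$ and $\Delta_2=d^5+d^3\pi+d\pi^2$.
Eliminating $\pi$ gives
\begin{align*}
d^6+\Delta_1d^3+\Delta_2d+\Delta_1^2=0.
\end{align*}
So there are at most six values of $d$.
Each determines $\pi$, and hence the set $\{w,w'\}$.

(ii) We have $\omega(c(w))=\chi(\alpha_1w^3+\alpha_2w^5)$ with $(\alpha_1,\alpha_2)\ne0$.
The quantity to be bounded is $\rE_d\rE_w\,\omega(c(w))\omega(c(w+d))$, where $w$ is uniform on the field and $d$ is uniform on the $L$ vectors $(0,r)$.
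Using $\chi(u^2)=\chi(u)$, we find that the product equals
\begin{align*}
\omega(c(d))\,\chi\bigl(w^4(\alpha_2d+\alpha_1^2d^2+\alpha_1^4d^8+\alpha_2^4d^{16})\bigr).
\end{align*}
Its mean over $w$ is zero unless $d$ is a root of the inner polynomial.
That polynomial is nonzero and has at most $16$ roots.
\end{IEEEproof}

\subsection{Bob's error probability}
Bob receives $(\bG c(w)+\nu,y')$, where the noise $(\nu,y')$ is independent of $w$.
We write $P$ for the distribution of the noise, both on one block and on all the blocks.
Put $\theta:=1/(1+\rho)$.

An error requires some $w'\ne w$ for which $\Delta=c(w)+c(w')$ satisfies $P(\nu+\bG\Delta,y')\ge P(\nu,y')$.
By Lemma \ref{L4}(i), any fixed $\Delta$ arises in this way for at most $12$ of the $ML$ values of $w$.
Hence, given the noise, the error probability is at most the smaller of $1$ and
\begin{align*}
\frac{12}{ML}\sum_{\Delta\in\bF_2^{2K}}\Bigl(\frac{P(\nu+\bG\Delta,y')}{P(\nu,y')}\Bigr)^\theta.
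\end{align*}
It is therefore at most the $\rho$-th power of this expression.
The sum runs over the whole space, so it is a product over the blocks.
We obtain $\epsilon_B(\Phi)\le12(ML)^{-\rho}\prod_iF(G_i)$, where
\begin{align*}
F(G):=\rE_{\nu,y'}\Bigl(\sum_{u\in\bF_2^\kappa}\Bigl(\frac{P(\nu+Gu,y')}{P(\nu,y')}\Bigr)^\theta\Bigr)^\rho.
\end{align*}
Separate the term $u=0$.
Jensen's inequality and $(1+x)^\rho\le1+x^\rho$ give
\begin{align*}
\rE_GF(G)&\le1+\frac{Q^\rho}{|\cX|^{b\rho}}\sum_{y'}\Bigl(\sum_\nu P(\nu,y')^\theta\Bigr)^{1+\rho}\\
&=1+Q^\rho e^{-bE_0(\rho|W^B,p_\mix)}.
\end{align*}
Now (\ref{e3}) follows from (\ref{c1}) and $Q^N=(ML)^2$.

\subsection{Eve's information}
We first reduce the problem to one block by interpolation, a method used for secrecy in \cite{MBGYA,Dupuis}.
For a real function $h$ on $\bF_2^{2K}$, define
\begin{align*}
(Th)(m,c_0):=\rE_{c\sim\mu_m}h(c+c_0)-\rE h,
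\end{align*}
where $\rE h$ and all norms refer to uniform distributions.
We have $\|Th\|_1\le2\|h\|_1$.
Parseval's identity and Lemma \ref{L4}(ii) give $\|Th\|_2^2\le(16/L)\|h\|_2^2$.
Both bounds hold for complex $h$ as well, so the Riesz--Thorin theorem yields
\begin{align}
\|Th\|_{1+s}^{1+s}\le2^{1-s}\Bigl(\frac{16}L\Bigr)^s\|h\|_{1+s}^{1+s}\le\frac{16}{L^s}\|h\|_{1+s}^{1+s}.\label{c2}
\end{align}

Let $q$ be the distribution of Eve's output $\zeta=(z,z')$ when the input is $\bG c$ with $c$ uniform on $\bF_2^{2K}$.
Put $h_\zeta(c):=W^E_{\bG c}(\zeta)/q(\zeta)$, so that $\rE h_\zeta=1$.
Given $m$, Eve's output has density $1+(Th_\zeta)(m,0)$ with respect to $q$.
The mutual information is at most the mean divergence from $q$.
Hence Lemma \ref{L2} gives
\begin{align*}
I_E(\Phi)\le\frac1s\,\rE_{\zeta\sim q}\rE_m|(Th_\zeta)(m,0)|^{1+s}.
\end{align*}
The shift $z\mapsto z+\bG c_0$ preserves $q$ and translates $h_\zeta$ by $c_0$.
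So we may replace $0$ by a uniform $c_0$, and (\ref{c2}) gives
\begin{align}
I_E(\Phi)\le\frac{16}{sL^s}\,\rE_{\zeta\sim q}\|h_\zeta\|_{1+s}^{1+s}=\frac{16}{sL^s}\prod_{i=1}^N\Psi(G_i).\label{c3}
\end{align}
Here, with $(\nu,z')$ denoting Eve's noise on one block,
\begin{align*}
\Psi(G):=\rE_{\nu,z'}\Bigl(\frac{Q\,P(\nu|z')}{\sum_uP(\nu+Gu|z')}\Bigr)^s.
\end{align*}

It remains to bound $\rE_G\Psi(G)$.
Fix $z'$ and write $\pi:=P(\cdot|z')$.
Let $\eta$ be a median of $\pi(\nu)$ under $\nu\sim\pi$, so that $\eta^s\le2\rE_{\nu\sim\pi}\pi(\nu)^s$.
For fixed $\nu$, put
\begin{align*}
\Sigma:=\sum_{u\ne0}\pi(\nu+Gu)\,1[\pi(\nu+Gu)\le\eta].
\end{align*}
Then
\begin{align*}
\rE_G\Sigma\ge\frac{Q-1}{2|\cX|^b}\ge\frac Q{4|\cX|^b},
\end{align*}
and the variance of $\Sigma$ is at most $\eta\,\rE_G\Sigma$ by pairwise independence.

If $\Sigma\ge\rE_G\Sigma/2$, the ratio in $\Psi(G)$ is at most $8|\cX|^b\pi(\nu)$.
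By Chebyshev's inequality, the opposite event has probability at most
\begin{align*}
\min\{1,16\eta|\cX|^b/Q\}\le(16\eta|\cX|^b/Q)^s.
\end{align*}
On that event, the ratio is at most $Q$ because of the term $u=0$.
Therefore
\begin{align*}
\rE_G\Psi(G)&\le(8^s+2\cdot16^s)\,|\cX|^{bs}\,\rE_{\nu,z'}P(\nu|z')^s\\
&\le40\,e^{b\psi(s|W^E,p_\mix)}.
\end{align*}
Combining this with (\ref{c1}) and (\ref{c3}) proves (\ref{e4}).

\section{Proof of Theorem \ref{T3}}\label{aD}
\subsection{The table}
List the field as $u_1,\ldots,u_Q$, and choose $\tau(u_1),\tau(u_2),\ldots\in\Omega$ by Lemma \ref{L3}.
Below, $K$ ranges over the kernels $K_{\lambda\lambda'}$ and their transposes.
For each $K$, put $B:=\lceil2\sqrt{Q\bar r}\,\rceil$, so that $2\le B\le3\sqrt{Q\bar r}$.
Define
\begin{align*}
\Sigma_t(K,x,\beta):=\sum_{j\le t}\chi(\beta u_j)\bigl(K(x,\tau(u_j))-r\bigr).
\end{align*}
There is one test for each $(K,x,\beta)$ and one for each $(K,\beta,\beta')$.
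With $D:=\lceil\log(2\Lambda)\rceil=O(\log n)$, their increments at step $t$ are, respectively,
\begin{align*}
\frac{\chi(\beta u_t)\bigl(K(x,\tau(u_t))-r\bigr)}{B},\qquad
\frac{\chi(\beta u_t)\,\Sigma_{t-1}(K,\tau(u_t),\beta')}{6DB\lceil\sqrt Q\,\rceil}.
\end{align*}
Both have mean zero, because every row and every column of $K$ has mean $r$.
The first is at most $1/2$ in absolute value.

We claim that
\begin{align}
|\Sigma_t(K,x,\beta)|\le3DB\quad\text{for all }t,K,x,\beta.\label{d1}
\end{align}
If (\ref{d1}) holds before step $t$, every increment of the second kind up to step $t$ is at most $1/(2\sqrt Q)$ in absolute value.
Thus Lemma \ref{L3} applies up to step $t$.
Put $h:=\sum_{j\le t}K(x,\tau(u_j))$.
For a test of the first kind, the squared increments sum to at most $(h+Qr)/B^2$.
The test with $\beta=0$ gives
\begin{align*}
\frac{h-Qr}B\le D+\frac{h+Qr}{2B},
\end{align*}
that is, $h\le2BD+3Qr$.
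Hence $(h+Qr)/B^2\le D+1\le2D$, and Lemma \ref{L3} gives (\ref{d1}) at step $t$.
This proves the claim by induction.

For a test of the second kind, the squared increments sum to at most $1/4$.
Lemma \ref{L3} then shows that the part of the sum in Condition \ref{C2} in which $u'$ precedes $u$ has absolute value at most
\begin{align*}
2D\cdot6DB\cdot2\sqrt Q\le72D^2Q\sqrt{\bar r}.
\end{align*}
The transposed kernel gives the same bound for the other part.
Thus Condition \ref{C2} holds with $\gamma=144D^2$.

\subsection{Counting pairs of codewords}
\begin{lem}\label{L5}
Let $K_1,\ldots,K_N$ be kernels of the form $K_{\lambda\lambda'}$, with means $r_1,\ldots,r_N$, and put $X:=M\prod_i\bar r_i$.
Then
\begin{align*}
\frac1M\sum_{c\ne c'\in\cC}\prod_{i=1}^NK_i(\tau(c_i),\tau(c_i'))\le(6\gamma)^N\max\{X,\sqrt X\}.
\end{align*}
\end{lem}

\begin{IEEEproof}
Define
\begin{align*}
g_i(u,u'):=\bar r_i+\bigl(K_i(\tau(u),\tau(u'))-r_i\bigr)1[u\ne u'].
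\end{align*}
This function is non-negative, and it dominates $K_i(\tau(u),\tau(u'))$ when $u\ne u'$.
Expand it as $\sum_{\beta,\beta'}\hat g_i(\beta,\beta')\chi(\beta u+\beta'u')$.
Condition \ref{C2} and $1/Q\le\sqrt{\bar r_i}$ give
\begin{align*}
|\hat g_i(0,0)|\le2\gamma\bar r_i,\qquad|\hat g_i(\beta,\beta')|\le\gamma\sqrt{\bar r_i}/Q
\end{align*}
for $(\beta,\beta')\ne(0,0)$.

Classify the pairs $c\ne c'$ by the set $S$ of positions where they agree.
Its size $j$ is less than $k$.
Since $K_i\le1$, the contribution of $S$ is at most
\begin{align*}
&\frac1M\sum_{c,c'\in\cC}\prod_{i\in S}1[c_i=c_i']\prod_{i\notin S}g_i(c_i,c_i')\\
&\qquad=MQ^{-j}\sum_{\substack{\alpha,\alpha'\in\cC^\perp\\ \alpha_S=\alpha'_S}}\ \prod_{i\notin S}\hat g_i(\alpha_i,\alpha_i').
\end{align*}
Here we used $1[u=u']=Q^{-1}\sum_\beta\chi(\beta u+\beta u')$.

Next, classify the terms by the set $T$ of positions $i\notin S$ with $(\alpha_i,\alpha_i')\ne(0,0)$, and put $v:=|T|$.
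Any $k$ coordinates of $\cC$ are independent, so exactly $Q^{(i-k)^+}$ words of $\cC^\perp$ are supported in a given set of $i$ positions.
The word $\alpha$ is supported in $S\cup T$, and $\alpha+\alpha'$ is supported in $T$.
Hence there are at most $Q^{(j+v-k)^++(v-k)^+}$ terms for given $S$ and $T$.

Write $\bar r_i=Q^{-\ell_i}$, where $0\le\ell_i\le1$.
Let $\ell_S$, $\ell_T$ and $\ell_U$ be the sums of $\ell_i$ over $S$, over $T$ and over the remaining positions, and let $\ell$ be the total.
Then $X=Q^{k-\ell}$, and the contribution of $(S,T)$ is at most $(2\gamma)^NQ^{e}$, where
\begin{align*}
e:=k-j-v-\ell_U-\frac{\ell_T}2+(j+v-k)^++(v-k)^+.
\end{align*}
If $j+v\le k$, then $e\le k-\ell$, because $\ell_S\le j$ and $\ell_T\le v$.
If $j+v>k$, then
\begin{align*}
e=-\ell_U-\frac{\ell_T}2+(v-k)^+\le\frac{j-\ell}2+(v-k)^+.
\end{align*}
For $v\le k$, this is at most $(k-\ell)/2$, since $j<k$.
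For $v>k$, we have $v-k\le N-j-k=k/2-j$, and again $e\le(k-\ell)/2$.
There are at most $3^N$ pairs $(S,T)$, which completes the proof.
\end{IEEEproof}

\subsection{The error probability}
We use a blockwise form of the maximum mutual information decoder \cite{CKbook}.
For each $c'\in\cC$, Bob computes the joint type $\lambda_i'$ of $\tau(c_i')$ and the $i$-th received block.
He outputs a codeword that minimizes $\prod_i\bar r(\lambda_i')$.
Ties are counted as errors.

Let $\blam=(\lambda_1,\ldots,\lambda_N)$ be the types for the transmitted codeword $c$.
All the table values have the same type.
Therefore the $\lambda_i$ are i.i.d.\ and independent of $c$, with some distribution $P(\lambda)$.
Given $c$ and $\blam$, the received blocks are independent and uniform on the sets $T_{\lambda_i}(\tau(c_i))$.
Thus a competitor $c'$ has types $\blam'$ with probability $\prod_iK_{\lambda_i\lambda_i'}(\tau(c_i),\tau(c_i'))$.

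Put $X:=M\prod_i\bar r(\lambda_i)$.
An error requires a competitor with $M\prod_i\bar r(\lambda_i')\le X$.
There are at most $(b+1)^{N|\cX||\cY|}=e^{o(n)}$ vectors $\blam'$.
By Lemma \ref{L5} and the union bound, the error probability given $\blam$ is at most
\begin{align*}
\min\bigl\{1,\ e^{o(n)}\max\{X,\sqrt X\}\bigr\}\le e^{o(n)}X^\rho
\end{align*}
for $0\le\rho\le1/2$.
Averaging over $\blam$ gives
\begin{align}
\epsilon_B(\Phi_n)\le e^{o(n)}M^\rho\Bigl(Q^{-\rho}+\sum_\lambda P(\lambda)r(\lambda)^\rho\Bigr)^N.\label{d2}
\end{align}

Let $V$ be the conditional type of $\lambda$.
The standard estimates on types give
\begin{align*}
P(\lambda)&\le e^{-bD(V\|W|p_b)},\\
r(\lambda)&\le(b+1)^{|\cX|}e^{-bI(p_b:V)}.
\end{align*}
Put $\theta:=1/(1+\rho)$, and let $q$ be the second marginal of $\lambda$.
By Jensen's inequality and then H\"older's inequality,
\begin{align*}
&-D(V\|W|p_b)-\rho I(p_b:V)\\
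&\quad=(1+\rho)\,\rE_\lambda\log\frac{W_x(y)^\theta q(y)^{\rho\theta}}{V_x(y)}\\
&\quad\le(1+\rho)\log\sum_yq(y)^{\rho\theta}\sum_xp_b(x)W_x(y)^\theta\\
&\quad\le-E_0(\rho|W,p_b).
\end{align*}
So the sum in (\ref{d2}) is at most $b^{O(1)}e^{-bE_0(\rho|W,p_b)}$.
Since $Q^N=M^{3/2}$ and $N\log b=o(n)$, we conclude that
\begin{align*}
\epsilon_B(\Phi_n)\le e^{o(n)}\max\bigl\{M^{-\rho/2},\ M^\rho e^{-NbE_0(\rho|W,p_b)}\bigr\}.
\end{align*}
The theorem follows from $M=e^{nR+o(n)}$, $Nb=n-o(n)$ and the continuity of $E_0$ in $p$.

\end{document}
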